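\documentclass[10pt,conference]{IEEEtran}

\usepackage{cite}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Limits of Bounding Multiple Unicasts through Cycle Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shanmugam and Dimakis bounded the sum rate of a multiple unicast network with $m$ links by $O(\log m\log\log m)$ times a fractional cycle packing number. Their proof passes through an edge cut bound, and the factor comes from Seymour's theorem on directed feedback sets. We show that this factor is optimal for the edge cut bound up to a triple logarithm: on some networks the cut bound exceeds the packing number by a factor of $\Omega(\log m\log\log m/\log\log\log m)$. The previous lower bound was $\Omega(\log m)$. In particular, the integrality gap of directed feedback vertex set on $n$ vertices is not $O(\log n)$, and neither is the optimal loss of directed low-diameter decompositions.

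We also give a small network with $k$ sources on which the correlated and the independent rates, conjectured in the same work to be equal, differ by a factor of at least $k/4$ over every field.
\end{abstract}

\section{Introduction}

In the multiple unicast problem, $k$ sources send independent messages to $k$ destinations over an acyclic network with $m$ unit capacity links. No efficient way to compute the best sum rate is known. Shanmugam and Dimakis~\cite{sd} obtained a computable upper bound from the duality between index codes and Generalized Locally Repairable Codes (GLRCs), which was also found by Mazumdar~\cite{maz}. Their main theorem, together with the argument from~\cite{casl} on which it rests, is the chain
\begin{equation}\label{eq:chain}
\max\{R^{MU},r\}\le R^{CO}\le \tau\le O(\log m\log\log m)\,r .
\end{equation}
Here $R^{MU}$ is the linear sum rate and $R^{CO}$ is its relaxation to correlated sources. The numbers $r$ and $\tau$ are the fractional cycle packing number and the feedback vertex set number of a digraph on the links. The last inequality is due to Seymour~\cite{sey} and has an algorithmic form~\cite{enss}.

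Shanmugam, Asteris and Dimakis~\cite{sad} later identified $\tau$ with a slight strengthening of the generalized network sharing (GNS) cut bound~\cite{kta}, and showed that $\tau=O(\log^2k)\,r$. The rounding of Even \textit{et al.}~\cite{enrs} for subset feedback sets gives $O(\log k\log\log k)$.

The natural next step would be to remove the double logarithm. To our knowledge, the best lower bound on $\tau/r$ has remained the logarithmic one in~\cite{sey}. The same gap appears for directed low-diameter decompositions, whose loss was placed between $\Omega(\log n)$ and $O(\log n\log\log n)$ by Bringmann \textit{et al.}~\cite{bfhl}. Recent work treats structured digraphs~\cite{af} and proves hardness of approximating $\tau$ within any constant~\cite{oai}.

\subsection{Our Contributions:}
\noindent Our main result is that the double logarithm cannot be removed. We construct networks with
\[
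\frac{\tau}{r}=\Omega\left(\frac{\log m\,\log\log m}{\log\log\log m}\right),
\]
and the same bound holds with $k$ in place of $m$. This makes the last inequality of (\ref{eq:chain}) two-sided, up to a triple logarithm.

The proof has three steps. First, we prove a perimeter inequality for a box whose coordinates are indexed by a tree. It says that cuts in different coordinates have additive costs if they must be made in order. Second, we build a digraph from a product of expanders, one for each node of a tree of depth $J$. Every cycle must travel far in $J/2$ of the expanders, one at a time, and this gains a factor of order $J$ in the girth. Third, we show that every feedback vertex set yields ordered cuts to which the perimeter inequality applies.

Several ingredients have precedents. Sparse graphs of logarithmic girth are behind the known logarithmic lower bounds~\cite{sey,bfhl}. Our arcs generalize the lexicographic product, which was used to amplify coding gaps in~\cite{bkl}. Relations between cycle blocking sets and isoperimetry appear in work on the torus~\cite{bklo,ak}.

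Our second result concerns the conjecture of~\cite{sd} that $R^{MU}=R^{CO}$. A separation of $k^{1-\varepsilon}$ over any one fixed field was given in~\cite{sad}, which left open the case where the field is chosen to suit the network. We give an elementary separation of $k/4$ that holds over all fields at once.

We note two limits of this work. We do not remove the factor $\log\log\log m$. Also, our lower bound concerns $\tau/r$. It shows that bounding $R^{CO}$ by $\tau$ cannot give $R^{CO}=O(\log m)\,r$, but it does not decide that inequality.

\section{Definitions}

In this section, we recall the network model of~\cite{sd} and define the tree used in the rest of the paper.

\begin{definition}
A \textit{multiple unicast network} ${\cal G}$ is an acyclic network with unit capacity links, sources $s_i$ and destinations $d_i$. The source $s_i$ is fed by $\mathrm{mincut}(s_i,d_i)$ source links, which have no tail. The \textit{recoverability graph} of ${\cal G}$ has the links as vertices. A source link of $s_i$ points to the links entering $d_i$. Any other link points to the links entering its tail. $\hfill\lozenge$
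\end{definition}

A GLRC on a digraph is a vector linear code in which the symbol at each vertex is a linear function of the symbols at its out-neighbors. $R^{CO}$ is the best rate of a GLRC on the recoverability graph. $R^{MU}$ is the best rate when the sources are also required to be mutually independent.

\begin{definition}
For a digraph $\bar G(V,E)$, let $\tau(\bar G)$ be the least size of a \textit{feedback vertex set}, \textit{i.e.} a set meeting every directed cycle. Let $r(\bar G)$ be the largest total weight of a nonnegative weighting of the directed cycles that loads each vertex by at most $1$. The \textit{girth} $g(\bar G)$ is the least length of a directed cycle. Clearly $r\le |V|/g$. For a network, $\tau$ and $r$ refer to its recoverability graph. $\hfill\lozenge$
\end{definition}

Let $J$ be a large even integer, let $b=J^{12}$, and let $\Lambda$ be an integer with $4^J\le\Lambda\le5^J$. Asymptotic notation in the proofs refers to $J\to\infty$.

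Let $T$ be the complete ordered $b$-ary tree with $J$ nodes on each root-to-leaf path. Write $T_v$ for the subtree rooted at $v$ and $L_v$ for its number of leaves. Put
\[
\lambda_v=\Lambda L_v,\qquad N=\sum_{v\in T}\lambda_v=J\Lambda b^{J-1}.
\]
Then $\sum_{w\in T_v}\lambda_w\le J\lambda_v$ and $\log N=\Theta(J\log J)$. A node $w'$ is \textit{after} $w$ if all leaves of $T_{w'}$ lie to the right of all leaves of $T_w$.

Let $\Omega_v=\prod_{w\in T_v}[-1/\lambda_w,1/\lambda_w]$, with the uniform probability measure. We use the norm $\|y\|=\max\sum_w|y_w|$, where the sum is along a path from $v$ to a leaf and the maximum is over such paths. Its dual norm is given recursively by
\begin{equation}\label{eq:dual}
|a|_v=\max\Big\{|a_v|,\ \sum_{w\text{ child of }v}|a|_w\Big\}.
\end{equation}
We omit the subscript when $v$ is the root.

\begin{definition}
A \textit{causal labeling} of $\Omega_v$ is a family $(f_w)_{w\in T_v}$ of functions on $\Omega_v$. Each takes finitely many values, called labels, and possibly a blank value $*$. We require that:
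\begin{enumerate}
\item the set $\{f_w=\alpha\}$ is relatively open for each label $\alpha\ne *$;
\item $f_w$ does not depend on the coordinates after $w$.
\end{enumerate}
Given the coordinates outside $T_w$, let $\pi^-$ and $\pi^+$ be the laws of $f_w$ conditioned on $y_w<0$ and on $y_w>0$. The \textit{score} of $w$ is
\[
\sigma_w=\E\sum_{\alpha\ne *}|\pi^-(\alpha)-\pi^+(\alpha)|\in[0,2],
\]
where the mean is over the coordinates outside $T_w$. $\hfill\lozenge$
\end{definition}

\section{A perimeter inequality for causal labelings}

Separating the two halves of coordinate $w$ takes perimeter of order $\lambda_w$. Because of the maximum in (\ref{eq:dual}), one might expect a single surface to serve all nodes on a path. The following theorem shows that, for causal labelings, such sharing saves only a constant factor when the scores are of constant size.

\begin{theorem}\label{thm:per}
Let $(f_w)$ be a causal labeling of $\Omega_v$. Let $\psi:\Omega_v\to[0,1]$ be a Lipschitz function that vanishes wherever some $f_w$ is blank. Then
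\begin{equation}\label{eq:per}
\E|\nabla\psi|_v+J^5\lambda_v\E(1-\psi)\ge\sum_{w\in T_v}\lambda_w\Big(\frac{\sigma_w}{16}-\frac5J\Big).
\end{equation}
\end{theorem}

\begin{IEEEproof}
We use induction on the height of $v$. Name the children of $v$ as $1,\dots,b$ from left to right. Write a point as $(x,z_1,\dots,z_b)$, with $x=y_v$ and $z_i\in\Omega_i$. If $v$ is a leaf, the same proof applies with all sums over children empty.

Put $\lambda=\lambda_v$, $P=\E|\nabla\psi|_v$ and $\epsilon=\E(1-\psi)$. We may assume $P\le J\lambda$, since otherwise (\ref{eq:per}) is immediate.

\textit{Step 1: Two martingales.}
Choose a set $A$ of labels such that $\Pr(f_v\in A)$ differs by at least $\sigma_v/2$ between the halves $x<0$ and $x>0$. Let $\psi^1=\psi\one_{f_v\in A}$ and $\psi^0=\psi-\psi^1$. Any segment on which $f_v$ is not constant contains a blank point, and $\psi$ vanishes there. Hence $\psi^0$ and $\psi^1$ are Lipschitz. Almost everywhere, one of their gradients is $\nabla\psi$ and the other is zero.

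For $j\in\{0,1\}$ and $0\le i\le b$, let
\[
u_i^j=\E[\psi^j\mid x,z_{\le i}],\qquad u_i=u_i^0+u_i^1 .
\]
Martingale increments are orthogonal, and $\psi^j$ has conditional variance at most $1/4$. By Cauchy--Schwarz, for every $x$,
\begin{equation}\label{eq:mart}
\sum_{i,j}\E_z|u_i^j-u_{i-1}^j|\le\sqrt b=J^6 .
\end{equation}

Fix $x$ and $z_{<i}$. The functions $f_w$ with $w\in T_i$ do not depend on $z_{>i}$. So they form a causal labeling of $\Omega_i$, and $u_i$ vanishes at its blank points. Let $F_i(x,z_{<i})$ be the positive part of the right side of (\ref{eq:per}) for this labeling. Then $0\le F_i\le J\lambda/b$. With $F=\sum_i\E F_i$, it suffices to prove
\begin{equation}\label{eq:goal}
P+J^5\lambda\epsilon\ge F+\lambda\Big(\frac{\sigma_v}{16}-\frac5J\Big).
\end{equation}
Let $h$ be Lipschitz on $\Omega_i$ with $0\le h\le u_i$, and let $\kappa>0$. The induction hypothesis for $\min(h/\kappa,1)$ gives
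\begin{equation}\label{eq:ih}
\E_{z_i}\Big[\one_{h<\kappa}|\nabla h|_i+\frac{J^5\lambda}{b}(\kappa-h)^+\Big]\ge\kappa F_i .
\end{equation}

\textit{Step 2: A stopping time.}
Divide the range of $x$ into $2J^5$ equal intervals. A \textit{window} $W$ is a union of two consecutive intervals and has length $\Delta=2/(J^5\lambda)$. Write $\E_W$, $P_W$, $\epsilon_W$ and $F_W$ for the quantities above conditioned on $x\in W$.

Fix $W$ and let $Y(z)=\max_{x\in W}(1-\psi(x,z))$. Then $\E Y\le\epsilon_W+\Delta P_W$. Let $\iota(z)$ be the least $i\ge0$ with $\E[Y\mid z_{\le i}]>J^{-2}$, or $\infty$ if there is none. By Doob's maximal inequality,
\begin{equation}\label{eq:doob}
\Pr(\iota<\infty)\le J^2(\epsilon_W+\Delta P_W).
\end{equation}
Define the slack of the window as
\[
S_W=P_W-F_W+J^3\lambda(\epsilon_W+\Delta P_W)+2\lambda/J .
\]
The event $\{\iota\ge i\}$ depends only on $z_{<i}$. Suppose that on this event we use (\ref{eq:ih}) with $h_i$ and $\kappa_i$ satisfying
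\begin{equation}\label{eq:adm}
\kappa_i\ge1-J^{-2},\qquad(\kappa_i-h_i)^+\le\sum_j|u_i^j-u_{i-1}^j| .
\end{equation}
After averaging and summing over $i$, the right sides of (\ref{eq:ih}) total at least $F_W-J\lambda(J^{-2}+\Pr(\iota<\infty))$. By (\ref{eq:mart}), the terms with $(\kappa_i-h_i)^+$ total at most $\lambda/J$. With (\ref{eq:doob}), we get
\begin{equation}\label{eq:base}
\sum_i\E_W\big[\one_{\iota\ge i}\one_{h_i<\kappa_i}|\nabla h_i|_i\big]\ge P_W-S_W .
\end{equation}

\textit{Step 3: Two choices of $h_i$.}
First take $h_i=u_i$ and $\kappa_i=1-J^{-2}$. On $\{\iota\ge i\}$ we have $u_{i-1}\ge\kappa_i$, so (\ref{eq:adm}) holds. On the same event, $u_i<\kappa_i$ forces $\iota=i$. By (\ref{eq:base}) and Jensen's inequality,
\[
\sum_i\E_W[\one_{\iota=i}|\nabla\psi|_i]\ge P_W-S_W .
\]
Since $\sum_i|\nabla\psi|_i\le|\nabla\psi|_v$, it follows that
\begin{equation}\label{eq:dead}
\sum_i\E_W[\one_{\iota>i}|\nabla\psi|_i]\le S_W .
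\end{equation}

Next let $p_i^j=\min_{x\in W}u_{i-1}^j$, a function of $z_{<i}$, and take
\[
h_i=\sum_j\min(u_i^j,p_i^j),\qquad\kappa_i=p_i^0+p_i^1 .
\]
For every $z$ we have $\min_W\psi^0+\min_W\psi^1=\min_W\psi$. Indeed, if the right side is positive, then $f_v$ is constant on $W\times\{z\}$. Hence $\kappa_i\ge1-\E[Y\mid z_{<i}]$. Also $p_i^j\le u_{i-1}^j$, so (\ref{eq:adm}) holds. From (\ref{eq:base}), Jensen's inequality and (\ref{eq:dead}),
\[
\sum_{i,j}\E_W\big[\one_{\iota=i}\one_{u_i^j<p_i^j}|\nabla\psi^j|_v\big]\ge P_W-2S_W .
\]
The events $\{\iota=i\}$ are disjoint and $\sum_j\E_W|\nabla\psi^j|_v=P_W$. So the same sum over $\{u_i^j>p_i^j\}$ is at most $2S_W$. Using $|\partial_x\psi^j|\le|\nabla\psi^j|_v$ and Jensen's inequality again,
\begin{equation}\label{eq:above}
\sum_{i,j}\E_W\big[\one_{\iota=i}\one_{u_i^j>p_i^j}|\partial_xu_i^j|\big]\le2S_W .
\end{equation}

\textit{Step 4: The change across a window.}
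We claim that for $x,x'\in W$,
\begin{equation}\label{eq:shift}
|u_0^1(x)-u_0^1(x')|\le2\Delta S_W+2-u_0(x)-u_0(x').
\end{equation}
The event $\{\iota=0\}$ is deterministic. If it occurs, then (\ref{eq:doob}) and $F_W\le J\lambda$ give $S_W\ge P_W$, while the left side of (\ref{eq:shift}) is at most $\Delta P_W$. Otherwise, we split $\E_z[\psi^1(x,z)-\psi^1(x',z)]$ according to the value of $\iota$.

On $\{\iota=\infty\}$ we have $Y<1$, so $f_v$ is constant on $W\times\{z\}$. There the difference is at most $2-\psi(x,z)-\psi(x',z)$ in absolute value.

On $\{\iota=i\}$, which depends only on $z_{\le i}$, we may replace $\psi^1$ by $u_i^1$. With $p=p_i^1$ we have
\[
u_i^1=p+(u_i^1-p)^+-\big(u_i^0-(1-p)\big)^+-\zeta,
\]
where $0\le\zeta\le1-u_i$. Since $1-p\ge p_i^0$, the quantity $|u_i^1(x)-u_i^1(x')|$ is at most
\[
\sum_j\int_W\one_{u_i^j>p_i^j}|\partial_xu_i^j|+2-u_i(x)-u_i(x').
\]
Taking expectations and using (\ref{eq:above}) proves (\ref{eq:shift}).

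\textit{Step 5: Summing over windows.}
By (\ref{eq:shift}), the means of $\psi^1$ over the two intervals of $W$ differ by at most $2\Delta S_W+2\epsilon_W$. Every interval lies in two windows, except for the first and the last. Therefore $\sum_WP_W\le2J^5P$, $\sum_W\epsilon_W\le2J^5\epsilon$ and $\sum_WF_W\ge2J^5F-J\lambda$. As $P\le J\lambda$, this gives
\[
\sum_WS_W\le2J^5\big(P-F+J^3\lambda\epsilon+5\lambda/J\big).
\]
The means of $\psi^1$ over $x<0$ and $x>0$ differ by at least $\sigma_v/2-2\epsilon$. Hence
\[
\frac{\sigma_v}2-2\epsilon\le\frac8\lambda\Big(P-F+J^3\lambda\epsilon+\frac{5\lambda}J\Big)+4J^5\epsilon .
\]
Since $J^3+J^5/2+1/4\le J^5$, this implies (\ref{eq:goal}).
\end{IEEEproof}

\section{A digraph of large girth}

In this section, we construct the digraph and bound its girth. Let $\delta=N^{-2}$, and let $Q$ be the least power of two that is at least $N^3$.

\textit{Rounds.} For every leaf $\ell$ and every set $B$ of $J/2$ nodes on the path from the root to $\ell$, create $J^4$ \textit{rounds} $t$ with leaf $\ell$ and $B_t=B$. Number all rounds $1,2,\dots$, leaf by leaf from left to right. The rounds of a node $v$ are those whose leaf lies in $T_v$. Their number $n_v$ is at most $2^JJ^4L_v$. For large $J$ we have $2^JJ^4\log_2Q\le\Lambda$, so $Q^{n_v}$ divides $2^{\lambda_v}$.

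\textit{Factors.} Linnik's theorem~\cite{lin} states that the least prime congruent to $1$ modulo $M$ is at most $M^{O(1)}$. So there is a prime $q_v\equiv1\pmod{2^{\lambda_v+1}}$ with $\log q_v=\Theta(\lambda_v)$. The diagonal subgroup of $H_v=\mathrm{PSL}_2(\mathbb F_{q_v})$ is cyclic of order $(q_v-1)/2$. Choose in it an element $\gamma_v$ of order $Q^{n_v}$.

Let $X_v$ be the $4$-regular graph on $H_v$ with edges $\{h,hs\}$, where $s$ is
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
By Selberg's theorem, the edge expansion of these graphs is bounded below by a positive absolute constant~\cite[Sec.~4.4]{lub}. The degree is bounded, so the same holds for their line graphs. Integrating over level sets gives an absolute constant $c_0>0$ such that
\begin{equation}\label{eq:poin}
\E|\phi(e)-\phi(e')|\ge c_0\,\E|\phi(e)-\E\phi|
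\end{equation}
for every real function $\phi$ on the edges. Here $(e,e')$ is a uniform ordered pair of distinct edges with a common end.

We regard each edge of $X_v$ as an interval of length $1/\lambda_v$ and write $d_v$ for the path metric. Left multiplication by $H_v$ is isometric and acts freely on the edges. Let $X=\prod_vX_v$, with the uniform probability measure $\mu$ and the metric
\[
\rho(x,x')=\max_{\text{root-to-leaf paths}}\ \sum_{v\text{ on the path}}d_v(x_v,x'_v).
\]

\textit{Cells.} Cut every edge into closed segments of length $\delta/J$. A \textit{cell} is a product of segments, one from each $X_v$. Two cells are \textit{close} if their distance is at most $\delta$. Their centers are then within $2\delta$. The number of cells is
\begin{equation}\label{eq:size}
n_0=\prod_v\frac{2|H_v|JN^2}{\lambda_v}=2^{\Theta(N)} .
\end{equation}
In probability statements we ignore cell boundaries, which have measure zero.

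\textit{Classes.} Fix one edge in every orbit of $\langle\gamma_v\rangle$. Each segment of $X_v$ is uniquely $\gamma_v^{a}\bar x_v$, where $\bar x_v$ lies in a fixed edge and $0\le a<Q^{n_v}$. Write $a$ in base $Q$. Index its digits $a_{v,t}$ by the rounds $t$ of $v$, with earlier rounds less significant. Let $Q_{v,t}$ be the place value of $a_{v,t}$.

Two cells lie in the same \textit{$t$-class} if they agree in $\bar x_v$ for every node $v$ that has a round $\le t$, and in all digits $a_{v,t'}$ with $t'\le t$. All $t$-classes have the same size, and they refine the $(t-1)$-classes.

Let $U_t$ be the isometry of $X$ that multiplies $x_v$ by $\gamma_v^{Q_{v,t}}$ for each $v\in B_t$. It permutes the $t$-classes by adding $1$ modulo $Q$ to each $a_{v,t}$ with $v\in B_t$. Each of its orbits on $t$-classes has size $Q$ and lies in one $(t-1)$-class.

Two $t$-classes are \textit{close} if they contain close cells. This relation is reflexive, symmetric and invariant under $U_t$.

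\begin{definition}
The digraph $\bar G_0$ has the cells as vertices. For every round $t$ and every ordered pair $C,C'$ of close $t$-classes, it has an arc of round $t$ from each cell of $C$ to each cell of $U_tC'$. A cell with center $x$ is \textit{exceptional} if $d_v(x_v,\gamma x_v)<1/4$ for some $v$ and some $\gamma\in\langle\gamma_v\rangle\setminus\{1\}$. The digraph $\bar G_1$ is obtained by deleting the exceptional cells. $\hfill\lozenge$
\end{definition}

\begin{lemma}\label{lem:girth}
The exceptional cells have measure $o(1/N)$, and $g(\bar G_1)\ge JN^2/16$.
\end{lemma}

\begin{IEEEproof}
Suppose $x_v$ lies on the edge $\{h,hs\}$ and $d_v(x_v,\gamma x_v)<1/4$. Then $h^{-1}\gamma h$ has word length at most $\lambda_v/4+2$. There are at most $64\cdot2^{\lambda_v/2}$ such elements, and fewer than $(q_v-1)/2$ choices of $\gamma$. The centralizer of $\gamma\ne1$ contains only diagonal and antidiagonal matrices. So at most $q_v-1$ elements $h$ conjugate $\gamma$ to a given element.

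Since $|H_v|=q_v(q_v^2-1)/2$ and $q_v>2^{\lambda_v}$, the fraction of such $h$ is at most $64\cdot2^{-\lambda_v/2}$. The sum over all nodes is at most $64N2^{-\Lambda/2}=o(1/N)$.

Now take a cycle of length $g$ in $\bar G_1$. We may assume $g<Q$, as $Q\ge JN^2$. Assign to each arc a round that creates it. Let $t$ be the least of these rounds, and suppose it is assigned $g'$ times.

Consider an arc of round $t'\ge t$ between cells with centers $x$ and $x'$. There are close cells with centers $y,y'$ such that $y$ is in the $t'$-class of $x$ and $U_{t'}y'$ is in the $t'$-class of $x'$. For each $v\in B_t$, this gives an integer $m_v$ with
\[
d_v(\gamma_v^{m_v}x_v,x'_v)=d_v(y_v,y'_v)
\]
and $m_v\equiv\one_{t'=t}\,Q_{v,t}\pmod{Q\,Q_{v,t}}$. The set $B_t$ lies on one path, so these distances sum to at most $2\delta$.

Around the cycle, the exponents for $v$ add up to $g'Q_{v,t}$ modulo $Q\,Q_{v,t}$. As $1\le g'<Q$, the resulting power of $\gamma_v$ is not the identity. The starting cell is not exceptional, so by the triangle inequality the distances for $v$ add up to at least $1/4$. Summing over $v\in B_t$ gives $2\delta g\ge J/8$.
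\end{IEEEproof}

\section{Bounds on feedback vertex sets}

In this section, we show that every feedback vertex set $D$ of $\bar G_0$ has measure $\Omega(1/N)$. We therefore assume throughout that $\mu(D)\le1/N$. The first lemma extracts one cut from each round.

\begin{lemma}\label{lem:sep}
For every round $t$ there are unions $A_t^0,A_t^1$ of $t$-classes such that:
\begin{enumerate}
\item no cell of $A_t^0$ is close to a cell of $A_t^1$;
\item each of them contains at most half of every $U_t$-orbit of $t$-classes;
\item the set $Z$ of cells that lie outside $A_t^0\cup A_t^1$ for some $t$ has $\mu(Z)\le3\mu(D)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Call a $t$-class \textit{dead} if it is contained in $D$, and \textit{live} otherwise. The arcs of round $t$ form an acyclic digraph on the live classes, since a cycle would lift to a cycle of $\bar G_0$ avoiding $D$. Fix a topological order $<$ of the live classes. In an orbit with $d$ dead classes, call the first $(Q/2-d)^+$ live classes \textit{low} and the last $(Q/2-d)^+$ \textit{high}. Let $A_t^1$ consist of the high classes, and let $A_t^0$ consist of the classes $C'$ for which $U_tC'$ is low. Property 2 is clear.

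Suppose $C$ is high, $U_tC'$ is low, and $C,C'$ are close. More than $Q/2$ residues $i$ modulo $Q$ have $U_t^iC$ live and $U_t^iC\le C$. More than $Q/2$ residues have $U_t^{i-1}C'$ live and $U_t^{i-1}C'\ge U_tC'$. For a residue with both properties,
\[
U_tC'\le U_t^{i-1}C'<U_t^iC\le C<U_tC',
\]
where the strict inequalities come from arcs. This contradiction proves property 1. In particular, $A_t^0$ and $A_t^1$ are disjoint, so they miss at most $2d$ classes of an orbit with $d$ dead classes.

Let $D_t$ be the union of the dead $t$-classes, and let $D_0=\emptyset$. Then $D_{t-1}\subseteq D_t\subseteq D$. Each $U_t$-orbit is inside $D_{t-1}$ or disjoint from it. So the cells outside $D_{t-1}\cup A_t^0\cup A_t^1$ have measure at most $2\mu(D_t\setminus D_{t-1})$. Summing over $t$ and adding $\mu(D)$ gives property 3.
\end{IEEEproof}

For $x\in X$, let $f_t(x)=j$ if $\rho(x,A_t^j)<\delta/2$, and let $f_t(x)=*$ if there is no such $j$. For a node $v$, let $f_v$ be the tuple of the $f_t$ over the rounds of $v$, and declare it blank if any entry is blank. Let
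\[
\psi(x)=\min_t\Big(1-\frac2\delta\,\rho(x,A_t^0\cup A_t^1)\Big)^+ .
\]
This function is $(2/\delta)$-Lipschitz. It equals $1$ outside $Z$ and vanishes wherever some $f_v$ is blank.

Independently for each $v$, choose a uniform ordered pair of distinct edges of $X_v$ with a common end. Identify their union with $[-1/\lambda_v,1/\lambda_v]$. This gives a random $1$-Lipschitz map from $\Omega$ to $X$, under which a uniform point has law $\mu$. We call it the \textit{random box}.

The $f_v$ pull back to a causal labeling of $\Omega$, because $A_t^j$ does not constrain the nodes whose rounds all exceed $t$. From now on, gradients and scores refer to this pullback, and expectations include the choice of the box. The gradient of $\psi$ vanishes almost everywhere on $\{\psi=1\}$, so
\begin{equation}\label{eq:psi}
\E|\nabla\psi|\le6N^2\mu(D)\le6N,\quad\E(1-\psi)\le3\mu(D).
\end{equation}

It remains to show that the scores are large. We first show that many labels of $v$ are rare as $x_v$ ranges over $X_v$. Put $\beta_v=2^{-J^2L_v/8}$.

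\begin{lemma}\label{lem:rare}
There are sets $M_v\subseteq X\setminus Z$ with $\sum_v\lambda_v\mu(M_v)\ge N/4$ such that, for every label $\alpha$ and almost every choice of the coordinates other than $x_v$,
\[
\Pr\nolimits_{x_v}\big(x\in M_v,\ f_v(x)=\alpha\big)\le\beta_v^2 .
\]
\end{lemma}

\begin{IEEEproof}
Let $\hat f_t$ equal $j$ on $A_t^j$ and $*$ elsewhere. It is a function of the $t$-class, and it agrees with $f_t$ outside $Z$. For a leaf $\ell$, let $\hat f_\ell$ be the tuple of the $\hat f_t$ over the rounds of $\ell$. For $v$ on the path to $\ell$, let $a_{v,\ell}$ be the block of digits $a_{v,t}$ for these rounds.

Let $\omega_{v,\ell}(x)$ be the probability that $\hat f_\ell(x)$ is unchanged when $a_{v,\ell}$ is resampled uniformly. Call $(v,\ell)$ \textit{sensitive} at $x$ if $\omega_{v,\ell}(x)\le2^{-J^2}$.

Fix $\ell$ and a set $B$ of $d=J/2$ nodes on its path. Fix everything except the blocks $a_{v,\ell}$ with $v\in B$. These range over a discrete cube $[R]^d$. Let $K$ be a level set of $\hat f_\ell$ in this cube, for a value without blanks. Reveal the digits round by round. In each of the $J^4$ rounds of $\ell$ with $B_t=B$, the required value of $\hat f_t$ has conditional probability at most $1/2$, by Lemma~\ref{lem:sep}. Hence $|K|\le2^{-J^4}R^d$.

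Let $K'\subseteq K$ consist of the points at which no $(v,\ell)$ with $v\in B$ is sensitive. An axis-parallel line meeting $K'$ contains more than $2^{-J^2}R$ points of $K$. So the projection of $K'$ along any axis has size at most $2^{J^2}|K|/R$. The Loomis--Whitney inequality~\cite{lw} bounds $|K'|^{d-1}$ by the product of these $d$ sizes. Thus
\[
|K'|^{d-1}\le\big(2^{J^2}|K|/R\big)^d\le2^{J^3/2-J^4}|K|^{d-1},
\]
and $|K'|\le2^{-J^3}|K|$.

Take a union bound over $B$. Outside a set of measure $\mu(Z)+2^{J-J^3}=o(1)$, more than $J/2$ nodes $v$ on the path to $\ell$ have $(v,\ell)$ sensitive.

Let $\xi_v(x)$ be the fraction of leaves $\ell$ of $T_v$ for which $(v,\ell)$ is sensitive. Summing over leaves gives $\sum_v\lambda_v\E\xi_v\ge(1/2-o(1))N$. Put $M_v=\{\xi_v\ge1/4\}\setminus Z$. Since $\E\xi_v\le\frac14+\frac34\mu(M_v)+\mu(Z)$, we get
\[
\sum_v\lambda_v\mu(M_v)\ge(1/3-o(1))N\ge N/4 .
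\]

Finally, fix everything except the digits of $x_v$, and write $\alpha=(\alpha_\ell)$. Consider the product of $\one_{\hat f_\ell=\alpha_\ell}/\omega_{v,\ell}$ over the leaves of $T_v$. The factor for $\ell$ does not depend on later blocks. Its mean given the earlier blocks is $0$ or $1$. So the product has mean at most $1$. On $M_v\cap\{f_v=\alpha\}$ it is at least $2^{J^2L_v/4}=\beta_v^{-2}$. Markov's inequality completes the proof.
\end{IEEEproof}

Within a single edge of $X_v$, most labels are not this rare. Expansion then forces their law to change between adjacent edges.

\begin{lemma}\label{lem:score}
$\sum_v\lambda_v\E\sigma_v\ge c_0N/10$.
\end{lemma}

\begin{IEEEproof}
Fix $v$. Condition on the coordinates outside $T_v$ and on the pairs of edges chosen for the proper descendants of $v$. Each edge $e$ of $X_v$, together with these pairs, defines a box. Write $\E_e$ for the mean over this box. For a label $\alpha$, let
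\[
\nu_e(\alpha)=\E_e[\psi\one_{f_v=\alpha}],
\]
and let $\bar\nu(\alpha)$ be its average over $e$.

For $h\ge0$, let $\mathrm{Ent}(h)=\E[h\ln h]-\E h\ln\E h$. If $h\not\equiv0$ is Lipschitz on an interval of length $s$, then
\[
\mathrm{Ent}(h)\le\frac{\mathrm{Var}(h)}{\E h}\le\max h-\min h\le s\,\E|h'| .
\]
On a product space, $\mathrm{Ent}(h)$ is at most the sum of the expected entropies in the single coordinates~\cite[Ch.~4]{blm}. Side $w$ of our box has length at most $2/\lambda_w$. By (\ref{eq:dual}), the sum of $|\partial_wh|$ over nodes of one depth is at most $|\nabla h|_v$. Summing a geometric series over the depths gives $\mathrm{Ent}(h)\le(4/\Lambda)\E_e|\nabla h|_v$.

Apply this to the Lipschitz functions $\psi\one_{f_v=\alpha}$ and sum over $\alpha$. As $\psi\ln(1/\psi)\le1$, we obtain
\[
\sum_\alpha\nu_e(\alpha)\ln\frac1{\nu_e(\alpha)}\le1+\frac4\Lambda\E_e|\nabla\psi|_v .
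\]
Let $\eta_v$ be the $\nu_e$-mass of the labels with $\nu_e(\alpha)<\beta_v$, averaged over $e$ and the conditioning. Since $\ln(1/\beta_v)\ge J^2L_v/12$,
\[
\lambda_v\eta_v\le12J^{-2}\big(\Lambda+4\E|\nabla\psi|_v\big).
\]
We have $\sum_v|\nabla\psi|_v\le J|\nabla\psi|$ and $\sum_v\Lambda\le N$. So (\ref{eq:psi}) gives $\sum_v\lambda_v\eta_v=O(N/J)$.

At most $2/\beta_v$ labels have $\bar\nu(\alpha)\ge\beta_v/2$. By Lemma~\ref{lem:rare}, they cover a part of $M_v$ of conditional measure at most $2\beta_v$. Recall that $\psi=1$ on $M_v$. Hence the labels with $\nu_e(\alpha)\ge\beta_v>2\bar\nu(\alpha)$ have expected $\nu_e$-mass at least $\mu(M_v)-2\beta_v-\eta_v$. Each of them satisfies $|\nu_e(\alpha)-\bar\nu(\alpha)|\ge\nu_e(\alpha)/2$. Applying (\ref{eq:poin}) to each label,
\[
\E\sum_\alpha|\nu_e(\alpha)-\nu_{e'}(\alpha)|\ge\frac{c_0}2\big(\mu(M_v)-2\beta_v-\eta_v\big).
\]
Dropping the weight $\psi$ turns the left side into $\E\sigma_v$ and changes it by at most $2\E(1-\psi)=o(1)$. Multiplying by $\lambda_v$ and summing gives $\sum_v\lambda_v\E\sigma_v\ge(c_0/8-o(1))N$.
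\end{IEEEproof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all large $n$, some digraph $\bar G(V,E)$ with at most $n$ vertices has a cycle, has no loops, and satisfies
\[
\frac{\tau(\bar G)}{r(\bar G)}\ge\frac{\tau(\bar G)\,g(\bar G)}{|V|}\ge c\,\frac{\log n\,\log\log n}{\log\log\log n}.
\]
\end{theorem}

\begin{IEEEproof}
Let $D$ be a feedback vertex set of $\bar G_0$ with $\mu(D)\le1/N$. Apply Theorem~\ref{thm:per} at the root and average over the random box. By (\ref{eq:psi}) and Lemma~\ref{lem:score},
\[
(6N^2+3J^5N)\,\mu(D)\ge\Big(\frac{c_0}{160}-\frac5J\Big)N .
\]
As $J^5\le N$, every feedback vertex set of $\bar G_0$ has measure $\Omega(1/N)$.

A feedback vertex set of $\bar G_1$, together with the exceptional cells, is one of $\bar G_0$. By Lemma~\ref{lem:girth}, $\tau(\bar G_1)=\Omega(n_0/N)$, and therefore
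\[
\tau(\bar G_1)\,g(\bar G_1)/n_0=\Omega(JN).
\]
Replacing $J$ by $J+2$ multiplies $J4^Jb^{J-1}$ by only $J^{O(1)}$, while $\Lambda$ ranges over $[4^J,5^J]$. So $N$ can be placed within a factor of $2$ of any large number. By (\ref{eq:size}), we can arrange $n_0\le n$ and $N=\Theta(\log n)$. Then $\log N=\Theta(J\log J)$ gives $J=\Theta(\log\log n/\log\log\log n)$. Take $\bar G=\bar G_1$.
\end{IEEEproof}

\textbf{Remark:} A directed low-diameter decomposition with diameter $d$ and loss $L$ deletes each arc with probability at most $L/d$ times its length. Any two vertices in a remaining strong component must be within distance $d$ in both directions~\cite{bfhl}. Split each vertex of $\bar G$ into an arc of length $|V|^2$, give the old arcs length $1$, and take $d=g|V|^2/3$. The deleted arcs must then meet every cycle, and their expected number is at most $6L|V|/g$. So Theorem~\ref{thm:main} gives $L=\Omega(\log n\log\log n/\log\log\log n)$.

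\section{Consequences for multiple unicasts}

In this section, we transfer Theorem~\ref{thm:main} to networks. Given a loopless digraph $\bar G$, define a network ${\cal G}(\bar G)$ with two relay nodes $o,o'$ and a pair $s_u,d_u$ for each vertex $u$. Its links are:
\begin{enumerate}
\item a bottleneck link $o\to o'$;
\item links $s_u\to o$ and $o'\to d_u$ for every vertex $u$;
\item a link $s_u\to d_w$ for every arc $(u,w)$ of $\bar G$.
\end{enumerate}
Each pair has mincut $1$, so each source has one source link.

\begin{theorem}\label{thm:net}
For all large $m$, there is a multiple unicast network with at most $m$ links for which $\tau$, and hence the GNS cut bound, is at least
\[
\Omega\left(\frac{\log m\,\log\log m}{\log\log\log m}\right)\cdot r,
\]
where $r\ge1$. The same holds with a bound $k$ on the number of sources in place of $m$.
\end{theorem}

\begin{IEEEproof}
Take ${\cal G}={\cal G}(\bar G)$ with $\bar G$ from Theorem~\ref{thm:main}. It has at most $n$ sources and at most $n^2+3n+1$ links. The cycles of its recoverability graph that avoid the bottleneck are the reversed cycles of $\bar G$, with source links as vertices and each arc subdivided once. Cycles through the bottleneck have total weight at most $1$ in any packing. Hence $r({\cal G})\le r(\bar G)+1\le2r(\bar G)$.

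Subdividing arcs does not change the feedback vertex set number, so $\tau({\cal G})\ge\tau(\bar G)$. Finally, every GNS cut has at least $\tau({\cal G})$ links~\cite{sad}.
\end{IEEEproof}

The same networks show that the first inequality of (\ref{eq:chain}) can be very loose for $R^{MU}$.

\begin{proposition}
For every even $k$, there is a network with $k$ sources such that $R^{CO}\ge r\ge k/2$ and $R^{MU}\le2$ over every field.
\end{proposition}

\begin{IEEEproof}
Let $\bar G$ consist of the two-cycles on $\{1,2\},\dots,\{k-1,k\}$, and take ${\cal G}(\bar G)$. Its recoverability graph has $k/2$ disjoint cycles, so $R^{CO}\ge r\ge k/2$.

In a code with independent sources, fix the messages of the even sources. The direct links into the odd destinations are then constant. So the bottleneck determines all odd messages, and their rates sum to at most $1$. The same holds for the even messages.
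\end{IEEEproof}

The last argument does not use linearity. The order $k$ is best possible, since $R^{CO}\le\sum_i\mathrm{mincut}(s_i,d_i)\le kR^{MU}$.

\section{Conclusion}

We determined the worst-case ratio of the feedback set bound to the fractional cycle packing number up to a factor of $O(\log\log\log m)$. In particular, the double logarithm in the bound of~\cite{sd} cannot be removed by better rounding of the packing program. The remaining loss comes from the arity $J^{12}$ in Theorem~\ref{thm:per}. We do not know whether a constant arity suffices.

For codes themselves, the question stays open. Gadouleau and Riis~\cite{gr} used strong products to combine large girth with high rate. The strong product of $g$ directed $g$-cycles has $n=g^g$ vertices, girth $g$ and a linear code of dimension $g^g-(g-1)^g$. So the worst-case ratio of the GLRC rate to $r$ lies between $\Omega(\log n/\log\log n)$ and $O(\log n\log\log n)$. By Theorem~\ref{thm:main}, a logarithmic upper bound would need a converse stronger than the feedback set bound.

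\end{document}
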